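\documentclass[10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Mean curvature flows with correlated noise]{Existence and uniqueness for mean curvature flows with spatially correlated noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove global existence and uniqueness, up to fattening, for the mean curvature flow forced by a Gaussian noise which is white in time and smoothly correlated in space. The dimension and the initial closed set are arbitrary. We give a pathwise formulation of the level set equation and establish a comparison principle for it, by measuring the separation of two flows with a distance that is itself moved by the noise. The noise may involve infinitely many space-dependent Hamiltonians, which need not be convex and need not commute. As a consequence, the Wong--Zakai approximations converge almost surely, through all singularities, with an algebraic rate for Lipschitz data.

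\smallskip\noindent 2020 Mathematics Subject Classification: 53E10, 60H15, 35D40, 60L50.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns sets $E(t)\subset\R^N$ whose boundaries move, at least formally, according to
\begin{equation}\label{law}
V(x,t)=-\kappa^{E(t)}(x)+\sum_{k\ge1}\sigma_k(x)\circ\dot W^k(t).
\end{equation}
Here $V$ is the outer normal velocity, $\kappa^{E(t)}$ is the mean curvature, the $W^k$ are independent Brownian motions, and the product is taken in the sense of Stratonovich. The forcing is thus a Gaussian field, white in time, with spatial covariance $\sum_k\sigma_k(x)\sigma_k(y)$. We only require $\sum_k\|\sigma_k\|_{C^8}<\infty$, which allows, for instance, every smooth periodic stationary covariance.

Laws of this kind go back to the model of Kawasaki and Ohta \cite{KO} for thermally fluctuating phase boundaries, and \eqref{law} is the version in which the noise has a positive correlation length. Since singularities appear already without noise, a global theory calls for a weak formulation. In the level set method \cite{CGG,ES,Giga} one looks for a function $u$ all of whose sublevel sets follow \eqref{law}. This leads to
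\begin{equation}\label{spde}
du+\sum_{k\ge1}H_k(x,Du)\circ dW^k=F(D^2u,Du,x)\,dt,
\end{equation}
with $H_k(x,p)=\sigma_k(x)|p|$ and $F$ the level set mean curvature operator. We shall treat \eqref{spde} for general one-homogeneous Hamiltonians $H_k$ and for a class of geometric operators $F$ that contains the smooth anisotropic and inhomogeneous curvature flows.

Let us review what is known. When the noise is \emph{constant in space}, the problem is well understood. Smooth solutions were studied in \cite{Fun,DLN}, graphs in \cite{DHR}, and the effect of the noise on fattening in \cite{DLN,SY}. The level set equation falls within the theory of pathwise viscosity solutions of Lions and Souganidis \cite{LS1,LS2,LS3,Sou}, which handles any number of paths provided that the Hamiltonians do not depend on $x$.

For Hamiltonians that depend on $x$, the available results require special structure. If the $H_k$ are \emph{linear} in $p$, the noise is a random flow of diffeomorphisms and can be removed by a change of variables \cite{CFO}; curvature flows with this kind of noise were constructed by Yip \cite{Yip}. Nonlinear Hamiltonians have been treated for a \emph{single path}. We refer to \cite{Sou} for first order equations, and to Friz, Gassiat, Lions and Souganidis \cite{FGLS} for second order equations whose Hamiltonian is the quadratic form of a Riemannian metric. Seeger \cite{See} proved existence by Perron's method in a general setting, assuming the comparison principle. For curvature flow with coloured noise in the normal direction, Yokoyama \cite{Yok} constructed short-time solutions in the plane. As far as we know, the comparison principle for \eqref{spde} has remained open as soon as several noncommuting Hamiltonians depend on $x$ and are nonlinear in $p$, and so has the existence of a unique evolution for \eqref{law} beyond singularities. We settle these questions here.

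Our starting point is the work of Chambolle, Morini, Novaga and Ponsiglione \cite{CMNP} on crystalline flows. They express comparison as a lower bound for the distance between two evolving sets, in a metric suited to the equation. They then observe that such a bound survives when the two sets obey slightly different laws, as long as the discrepancy is small compared with the distance. This makes the solutions of regularized problems a Cauchy sequence. We follow the same plan, regularizing the noise where they regularize the mobility.

The estimate of \cite{CMNP} cannot be used as it stands. It loses a factor $e^{-Lt}$, where $L$ is the spatial Lipschitz constant of the forcing, and $L$ blows up along any approximation of white noise. For one coefficient $\sigma_1>0$ a remedy is suggested by \cite{FGLS}: the noise does not shorten distances in the metric $\sigma_1^{-2}|dx|^2$. With two coefficients no such metric is available in general. We therefore \emph{let the distance move with the noise}, by solving the doubled Hamilton--Jacobi equation of Lions and Souganidis with initial datum $|x-y|$. To separate two sets at distance $\Delta$, this solution is needed only in a shell $|x-y|\simeq\Delta$. We show that it stays smooth there for a time \emph{independent of $\Delta$}, even if the two variables are driven by noises that differ by a small multiple of $\Delta$ (Proposition~\ref{step}). During that time the sets lose at most half of their distance, and then the construction can be restarted.

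The noise enters only through the flow of its characteristics, which we call the \emph{driver}. Our main results, Theorems~\ref{main} and~\ref{brownian}, state that for every bounded and uniformly continuous initial datum, \eqref{spde} has a unique global solution in the sense of Definition~\ref{deflevel}. It has the following properties.
\begin{itemize}
\item[(i)] (Comparison): ordered initial data give ordered solutions.
\item[(ii)] (Stability): the solution depends continuously on the driver, and in a locally Lipschitz way if the initial datum is Lipschitz.
\item[(iii)] (Wong--Zakai convergence): almost surely, it is the uniform limit of the viscosity solutions obtained by piecewise linear interpolation of the Brownian motions.
\item[(iv)] (Geometricity): the evolution of a sublevel set depends only on that set.
\item[(v)] (Generic non-fattening): all but countably many levels are almost surely negligible.
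\end{itemize}
For equations that are not geometric, the same estimates give convergence of the approximations for a short time, with arbitrary smooth Hamiltonians (Proposition~\ref{graphs}).

The paper is organized as follows. Section~\ref{sec:form} contains the pathwise formulation. The comparison principle is proved in Section~\ref{sec:comp}. In Section~\ref{sec:exist} we construct the solution by approximation and apply the theory to rough and Brownian noise. Section~\ref{sec:remarks} collects some complements.

\section{A pathwise formulation of the flow}\label{sec:form}

\subsection{Preliminaries}
We fix $N\ge2$ and $T>0$. The symbol $D$ denotes derivatives in space, $\hat p:=p/|p|$ and $\langle x\rangle:=(1+|x|^2)^{1/2}$. For $E\subset\R^N\times[0,T]$ we write $E(t)$ for the slice at time $t$. Distances from the empty set are infinite. We set
\[
\cT:=\R^N\times(\R^N\setminus\{0\}),\qquad \cT_1:=\R^N\times\{\tfrac12\le|p|\le2\},
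\]
and we let $\|f\|_j$ be the supremum on $\cT_1$ of $f$ and of its derivatives up to order $j$. The Banach space $\cH$ consists of the functions $H\in C^8(\cT)$ which are positively one-homogeneous in $p$ and satisfy $\|H\|_8<\infty$.

The second order operator has the form
\[
F(M,p,x)=\tr\bigl(a(x,p)a(x,p)^TM\bigr)+b(x,p),
\]
where the matrix $a$ and the scalar $b$ satisfy:
\begin{itemize}
\item[H1)] $a$ and $b$ are positively homogeneous in $p$, of degrees $0$ and $1$, and $a(x,p)^Tp=0$;
\item[H2)] $a$ and $b$ are bounded and Lipschitz continuous on $\cT_1$.
\end{itemize}
The mean curvature flow corresponds to $a=I-\hat p\otimes\hat p$ and $b=0$.

\begin{remark}\label{invert}
Let $n\ge0$, and let $\Theta$ map $\R^n\times\{\frac1{16}\le|\zeta|\le16\}$ into $\R^n\times\R^N$, with $\|\Theta-\Id\|_{C^2}\le\e$. If $\e$ is below a dimensional constant, then $\Theta$ is a diffeomorphism from $\{\frac18<|\zeta|<8\}$ onto an open set containing $\{\frac14\le|\zeta|\le4\}$, and $\|\Theta^{-1}-\Id\|_{C^2}\le C\e$. Indeed, multiplying $\Theta-\Id$ by a cut-off function of $\zeta$, we obtain a small perturbation of the identity of the whole space.
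\end{remark}

\subsection{Drivers and transported functions}
For $H\in C([0,T];\cH)$ consider the equation
\begin{equation}\label{pde}
\partial_tu+H(x,Du,t)=F(D^2u,Du,x)
\end{equation}
and the characteristic system of its first order part,
\begin{equation}\label{char}
\dot X=D_pH(X,P,t),\qquad \dot P=-D_xH(X,P,t).
\end{equation}
By Euler's identity $p\cdot D_pH=H$, the flow of \eqref{char} preserves the form $p\cdot dx$. The next definition retains the properties of this flow that make sense without time derivatives.

\begin{definition}\label{defdriver}
A \emph{driver} is a family of $C^3$ maps $\Phi_{s,t}=(X_{s,t},P_{s,t}):\cT\to\cT$, with $s,t\in[0,T]$ in either order, such that:
\begin{itemize}
\item[(a)] $\Phi_{t,t}=\Id$ and $\Phi_{r,t}\circ\Phi_{s,r}=\Phi_{s,t}$;
\item[(b)] $X_{s,t}$ and $P_{s,t}$ are positively homogeneous in $p$, of degrees $0$ and $1$, and $P_{s,t}\cdot dX_{s,t}=p\cdot dx$;
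\item[(c)] $\Phi_{s,t}$ and its derivatives up to order three are continuous in $(s,t,x,p)$, and
\[
\varpi_\Phi(h):=\sup_{|t-s|\le h}\|\Phi_{s,t}-\Id\|_3\to0\qquad\text{as }h\to0.
\]
\end{itemize}
We set $\rho(\Phi,\Psi):=\sup_{s,t}\|\Phi_{s,t}-\Psi_{s,t}\|_3$. A driver is \emph{regular} if it is the flow of \eqref{char} for some $H\in C([0,T];\cH)$. It is \emph{admissible} if it is a limit of regular drivers with respect to $\rho$.
\end{definition}

We shall see in Section~\ref{sec:noise} that Brownian noise gives admissible drivers.

\begin{definition}
Let $\vp$, $D\vp$ and $D^2\vp$ be continuous on a relatively open subset of $\R^N\times[0,T]$, with $D\vp\ne0$. We say that $\vp$ is \emph{transported} by $\Phi$ if, for every $(x,s)$ in its domain, the \emph{characteristic} $(X_t,P_t):=\Phi_{s,t}(x,D\vp(x,s))$ satisfies
\[
\vp(X_t,t)=\vp(x,s),\qquad D\vp(X_t,t)=P_t,
\]
in both directions of time, as long as $(X_t,t)$ stays in the domain.
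\end{definition}

\begin{lemma}\label{transport}
Let $O\subset\R^N$ be open, let $\vp_0\in C^2(O)$ with $D\vp_0\neq0$, and let $I$ be an interval containing $s$. Set $(X_t(x),P_t(x)):=\Phi_{s,t}(x,D\vp_0(x))$. If $X_t$ is a diffeomorphism of $O$ onto its image for all $t\in I$, then the formula $\vp(X_t(x),t):=\vp_0(x)$ defines a transported function.

In particular, $\vp_0$ has a transported extension near each point $(x_0,s)$, and:
\begin{itemize}
\item[(i)] if $\rho(\Phi^n,\Phi)\to0$, the extensions given by $\Phi^n$ converge to $\vp$, with two space derivatives, uniformly in a fixed neighbourhood of $(x_0,s)$;
\item[(ii)] if $\vp_0$ is smooth in $x$ and in a parameter $\xi$, the derivatives of $\vp$ in $(x,\xi)$ up to order two are continuous in $(x,\xi,t)$.
\end{itemize}
\end{lemma}

\begin{proof}
Differentiating the formula and using Definition~\ref{defdriver}(b), we get
\[
D\vp(X_t,t)\cdot dX_t=D\vp_0\cdot dx=P_t\cdot dX_t .
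\]
Hence $D\vp(\cdot,t)=P_t\circ X_t^{-1}$, which is of class $C^1$, with derivative continuous in $(x,t)$. By Definition~\ref{defdriver}(a), the characteristics of $\vp$ are the curves $t\mapsto(X_t(x),P_t(x))$, so $\vp$ is transported. Since $X_t\to\Id$ locally in $C^1$ as $t\to s$, the remaining statements follow from the inverse function theorem.
\end{proof}

\begin{lemma}\label{order}
Let $O\Subset O'$ be open sets, and let $\vp_1,\vp_2$ be transported by $\Phi$ in $O'\times I$, where $I$ is a neighbourhood of $t_0$. Assume that $\vp_1\le\vp_2$ in $O'\times\{t_0\}$, with strict inequality on $\partial O\times\{t_0\}$. Then $\vp_1\le\vp_2$ in $\overline O\times I'$ for some interval $I'$ around $t_0$. If $\vp_1$ depends continuously on a parameter in a compact set, $I'$ can be taken independent of it.
\end{lemma}

\begin{proof}
Choose $I'$ so short that $\vp_1<\vp_2$ on $\partial O\times I'$ and that $X_{s,t}(x,p)\in O'$ for $x\in\overline O$ and $s,t\in I'$. A positive maximum of $(\vp_1-\vp_2)(\cdot,s)$ over $\overline O$ would be interior, so the two gradients would agree there. The two functions would then share a characteristic, along which their difference is constant. At time $t_0$ this gives a contradiction.
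\end{proof}

Given two drivers, the product $\Phi^1\times\Phi^2$ preserves the form $p_1\cdot dx_1+p_2\cdot dx_2$. The notion of transported function and the two lemmas therefore extend, with the same proofs, to functions $w(x_1,x_2,t)$ such that $D_{x_1}w\ne0$ and $D_{x_2}w\ne0$. If $\vp_i$ is transported by $\Phi^i$, then $\vp_1(x_1,t)+\vp_2(x_2,t)$ is transported by the product.

\subsection{The pathwise formulation}
The following definition combines the superflows of \cite{CMNP} with the test functions of \cite{LS1}.

\begin{definition}\label{defflow}
A closed set $E\subset\R^N\times[0,T]$ is a \emph{superflow} for $(F,\Phi)$ if the following hold.
\begin{itemize}
\item[(a)] {\sc Left continuity:} each $(x,t)\in E$ with $t>0$ is a limit of points $(x_j,t_j)\in E$ with $t_j<t$.
\item[(b)] {\sc Differential inequality:} let $(x_0,t_0)\in E$ with $0<t_0<T$, let $\vp$ be transported by $\Phi$ near this point, and let $\gamma$ be a $C^1$ function of time. If the restriction of $\vp-\gamma$ to $E$ has a local maximum at $(x_0,t_0)$, then
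\begin{equation}\label{ineq}
\gamma'(t_0)+F\bigl(D^2\vp(x_0,t_0),D\vp(x_0,t_0),x_0\bigr)\le0.
\end{equation}
\end{itemize}
\end{definition}

To reverse the orientation we set
\[
\check F(M,p,x):=-F(-M,-p,x),\qquad\check\Phi_{s,t}(x,p):=\bigl(X_{s,t}(x,-p),-P_{s,t}(x,-p)\bigr).
\]
Then $\check F$ satisfies H1) and H2), and $\check\Phi$ is a driver. If $\Phi$ is generated by $H$, then $\check\Phi$ is generated by $-H(x,-p,t)$.

\begin{definition}\label{deflevel}
A lower semicontinuous function $u:\R^N\times[0,T]\to\R$ is a \emph{level set supersolution} with driver $\Phi$ if $\{u\le\lambda\}$ is a superflow for $(F,\Phi)$ for every $\lambda$. An upper semicontinuous function is a \emph{level set subsolution} if $\{u\ge\lambda\}$ is a superflow for $(\check F,\check\Phi)$ for every $\lambda$. A \emph{level set solution} is a function with both properties.
\end{definition}

\subsection{Pathwise versus viscosity solutions}
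Let $H\in C([0,T];\cH)$, and extend it to later times by $H(\cdot,T)$. We use two classical facts on the geometric equation \eqref{pde}; see \cite{CGG,ES}, and \cite{BSS,Giga} for coefficients depending on $x$. First, for every bounded and uniformly continuous initial datum there is a bounded continuous viscosity solution, defined for all positive times. Second, if $u$ is a continuous viscosity solution, then $-\chi_{\{u\le\lambda\}}$ is a viscosity supersolution for every $\lambda$.

\begin{lemma}\label{visc}
Let $u$ be a continuous viscosity solution of \eqref{pde} in $\R^N\times[0,\infty)$, and let $\Phi$ be the flow of \eqref{char}. Then the restriction of $u$ to $\R^N\times[0,T]$ is a level set solution with driver $\Phi$.
\end{lemma}

\begin{proof}
By symmetry it suffices to consider $E=\{u\le\lambda\}$. If a test function $\psi$ has a local maximum on $E$ at some point, then $-\chi_E-\psi$ has a local minimum there. If (a) failed at some point, we could take $\psi=-t$, and the supersolution inequality would read $-1\ge0$.

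As for (b), a transported function $\vp$ is now $C^1$ in time, by the formula in Lemma~\ref{transport}. Differentiating along the characteristics gives $\partial_t\vp+H(x,D\vp,t)=0$. The supersolution inequality for $\psi=\vp-\gamma$ is then \eqref{ineq}.
\end{proof}

\section{The comparison principle}\label{sec:comp}

\subsection{Uniform left continuity}
We begin by showing that a superflow cannot invade a ball too quickly.

\begin{lemma}\label{left}
There is $C_0$, depending only on $N$ and $F$, with the following property. Let $E$ be a superflow for $(F,\Phi)$, and let $C_0(\varpi_\Phi(\tau)+\sqrt\tau)\le r\le1$. If $0\le t-s\le\tau$, then every point of $E(t)$ lies within distance $r$ of $E(s)$.
\end{lemma}

\begin{proof}
Assume that $\overline B_r(x_0)\cap E(s)=\emptyset$. We transport $-|x-x_0|$ from time $s$. In the variable $\zeta=(x-x_0)/r$, the map $X_t$ of Lemma~\ref{transport} is within $C\varpi_\Phi(\tau)/r$ of the identity in $C^2(\{\frac1{16}\le|\zeta|\le16\})$. If $C_0$ is large, Remark~\ref{invert} yields a transported function $\vp$, defined for $r/4<|x-x_0|<4r$ and $0\le t-s\le\tau$, such that
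\[
\bigl|\vp+|x-x_0|\bigr|\le\frac r{20},\qquad |F(D^2\vp,D\vp,x)|<\frac{C'}r,
\]
with $C'=C'(N,F)$. We may also assume that $C'\tau/r\le r/20$.

Suppose that $E$ meets $\overline B_{r/2}(x_0)$ for the first time after $s$ at some $t_1\le s+\tau$. By left continuity, there is $(x_2,t_2)\in E$ with $s<t_2<t_1$ and $|x_2-x_0|<3r/5$. Set
\[
\gamma(t):=\frac{C'}r(t-s)+\frac\e{t_1-t},
\]
and maximize $\vp-\gamma$ over $E\cap(\overline B_r(x_0)\times[s,t_1))$. On this set $|x-x_0|>r/2$. For small $\e$ the value at $(x_2,t_2)$ exceeds $-4r/5$. Hence the maximum is attained at a point with $|x-x_0|<r$, and with $t>s$ because $E(s)$ misses the ball. Since $\gamma'\ge C'/r$, this contradicts \eqref{ineq}. Thus $x_0\notin E(t)$ for $0\le t-s\le\tau$.
\end{proof}

\subsection{Doubling the variables}
The next lemma is a pathwise version of the theorem of sums. We reduce it to the classical one by a sup-convolution with transported paraboloids, a device used by Lions and Souganidis for Hamiltonians independent of $x$ \cite{LS3,Sou}.

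\begin{lemma}\label{sums}
For $i=1,2$, let $F_i$ satisfy H1) and H2), and let $E_i$ be a superflow for $(F_i,\Phi^i)$. Let $z_0=(x_1,x_2)\in E_1(t_0)\times E_2(t_0)$ with $0<t_0<T$. Let $w$ be transported by $\Phi^1\times\Phi^2$ near $(z_0,t_0)$, and let $\gamma\in C^1$. Assume that the restriction of $w-\gamma$ to $\{(y_1,y_2,t):y_i\in E_i(t)\}$ has a local maximum at $(z_0,t_0)$, and write $Dw(z_0,t_0)=(p_1,p_2)$. Then for every $\mu>0$ there are symmetric matrices $M_1,M_2$ such that
\[
\diag(M_1,M_2)\ge D^2w(z_0,t_0)-\mu I,\qquad \gamma'(t_0)+F_1(M_1,p_1,x_1)+F_2(M_2,p_2,x_2)\le0 .
\]
\end{lemma}

\begin{proof}
We may assume that $z_0=0$ and $w(0,t_0)=\gamma(t_0)=0$. Set $Q:=D^2w(0,t_0)-\frac\mu2I$, and choose first $\delta>0$ and then $\e>0$ so that
\begin{equation}\label{param}
\delta\|Q\|^2\le\frac\mu2,\qquad \frac1\e>\frac1\delta+2\|Q\|,\qquad \e\|Q\|^2\le\frac\mu{16}.
\end{equation}

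\noindent{\it Step 1.} (Sup-convolution) Let $\vp_i^\xi$ be the extension, transported by $\Phi^i$, of
\[
\vp_i^\xi(y,t_0)=p_i\cdot y-\frac{|y-\xi|^2}{2\e}.
\]
If $r$ is small, it is defined for $|y|<2r$, $|\xi|\le r$ and $t$ close to $t_0$. For $z=(y_1,y_2)$ and $\xi=(\xi_1,\xi_2)$ set
\[
S^\xi(z,t):=\vp_1^{\xi_1}(y_1,t)+\vp_2^{\xi_2}(y_2,t)+\tfrac12Q\xi\cdot\xi .
\]
Since $\e\|Q\|\le\frac12$, we have $\frac12Q\xi\cdot\xi-\frac1{2\e}|z-\xi|^2\le\frac12Qz\cdot z+\e\|Q\|^2|z|^2$. Reducing $r$, we infer from Taylor's formula that
\begin{equation}\label{strict}
S^\xi(z,t_0)\le w(z,t_0)-\frac\mu8|z|^2\qquad\text{for }z\in B_{2r}\times B_{2r}.
\end{equation}
By Lemma~\ref{order}, $S^\xi\le w$ on $\overline B_r\times\overline B_r$ for $t$ close to $t_0$, uniformly in $\xi$. Define
\[
U_i(\xi,t):=\max\{\vp_i^\xi(y,t):\ y\in E_i(t),\ |y|\le r\},
\]
with $\max\emptyset=-\infty$. These functions are upper semicontinuous. For $r$ small, the hypothesis on $w-\gamma$ gives
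\begin{equation}\label{maxU}
U_1(\xi_1,t)+U_2(\xi_2,t)+\tfrac12Q\xi\cdot\xi-\gamma(t)\le0\qquad\text{near }(0,0,t_0).
\end{equation}
Taking $\xi=0$ and one of the $y_i$ equal to $0$ in \eqref{strict}, we also find that $\vp_i^0(y,t_0)\le-\frac\mu8|y|^2$ on $E_i(t_0)\cap\overline B_r$. Thus $U_i(0,t_0)=0$, and $y=0$ is the only maximizer. Let $c:=\mu r^2/16$. By compactness, if $(\xi,t)$ is close to $(0,t_0)$ and $U_i(\xi,t)\ge-c$, then all maximizers lie in the open ball $B_r$.

\smallskip\noindent{\it Step 2.} (The classical theorem of sums) Inequality \eqref{maxU} remains true near $(0,0,t_0)$ for the real valued functions $\widetilde U_i:=\max\{U_i,-c\}$. To apply \cite[Theorem~8.3]{CIL}, we must check that the time components $\beta$ of the parabolic superjets of $\widetilde U_i$ are bounded above near $(0,t_0)$. If $U_i(\xi,t)<-c$, then $\widetilde U_i$ is locally constant and $\beta=0$. Otherwise the jet is also a superjet of $U_i$. Freezing $\xi$, we may then use $\vp_i^\xi$ in \eqref{ineq} at a maximizer, with a function of time whose derivative is $\beta$. This gives the bound.

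The theorem provides $(\beta_i,0,Y_i)$ in the closure $\overline{\mathcal P}^{2,+}\widetilde U_i(0,t_0)$ of the superjets, such that
\[
\beta_1+\beta_2=\gamma'(t_0),\qquad -\Bigl(\frac1\delta+\|Q\|\Bigr)I\le\diag(Y_1,Y_2)\le-Q+\delta Q^2 .
\]
By \eqref{param}, the matrices $M_i:=-Y_i$ satisfy the first assertion, and $I+\e Y_i>0$. It remains to prove that
\begin{equation}\label{goal}
\beta_i+F_i(-Y_i,p_i,0)\le0.
\end{equation}

\noindent{\it Step 3.} (Back to the sets) We drop the index $i$. By the definition of $\overline{\mathcal P}^{2,+}$, there are points $(\xi_j,t_j)\to(0,t_0)$, quadratic polynomials $f_j$ and functions $\gamma_j\in C^1$ such that $U(\xi,t)-f_j(\xi)-\gamma_j(t)$ has a local maximum at $(\xi_j,t_j)$, and
\[
U(\xi_j,t_j)\to0,\qquad D^2f_j\to Y,\qquad\gamma_j'(t_j)\to\beta.
\]
Let $y_j$ be a maximizer for $U(\xi_j,t_j)$. By Step 1, $y_j\to0$.

The function $\xi\mapsto\vp^\xi(y_j,t_j)-f_j(\xi)$ has a local maximum at $\xi_j$. By Lemma~\ref{transport}(ii), its Hessian there tends to $-\e^{-1}I-Y<0$. For large $j$ and $y$ near $y_j$, the function $\xi\mapsto\vp^\xi(y,t_j)-f_j(\xi)$ therefore has a critical point $\xi(y)$, of class $C^1$ in $y$, with $\xi(y_j)=\xi_j$. The critical value
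\[
\pi_j(y):=\vp^{\xi(y)}(y,t_j)-f_j(\xi(y))
\]
satisfies $D\pi_j(y)=(D_y\vp^\xi)(y,t_j)|_{\xi=\xi(y)}$. Hence $\pi_j$ is of class $C^2$, $D\pi_j(y_j)\to p$, and
\begin{equation}\label{hess}
D^2\pi_j(y_j)\to-\frac1\e I+\frac1{\e^2}\Bigl(\frac1\e I+Y\Bigr)^{-1}=-Y(I+\e Y)^{-1}\ge-Y .
\end{equation}

Transport $\pi_j$ from time $t_j$. Every $(y',t)$ close to $(y_j,t_j)$ lies on the characteristic of $\pi_j$ issuing from some $y$ close to $y_j$. This is also a characteristic of $\vp^{\xi(y)}$, because the gradients agree at $(y,t_j)$. Consequently $\pi_j(y',t)=\vp^{\xi(y)}(y',t)-f_j(\xi(y))$. If $y'\in E(t)$, it follows that
\[
\pi_j(y',t)-\gamma_j(t)\le U(\xi(y),t)-f_j(\xi(y))-\gamma_j(t)\le\pi_j(y_j,t_j)-\gamma_j(t_j).
\]
So \eqref{ineq} applies to $\pi_j-\gamma_j$ at $(y_j,t_j)$. Letting $j\to\infty$, and using \eqref{hess} and the monotonicity of $F$ in the matrix variable, we obtain \eqref{goal}.
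\end{proof}

\subsection{A distance that moves with the noise}
We come to the central estimate. The point is that $\eta$ and $h_0$ do not depend on $\Delta$, and that no time derivative of the drivers is involved.

\begin{proposition}\label{step}
There are $\eta=\eta(N)\in(0,\frac12)$ and $h_0=h_0(N,F)>0$ with the following property. Let $0<\Delta\le1$ and $0<s'-s\le h_0$. Let $\Phi,\Psi$ be drivers such that, for all $t\in[s,s']$,
\begin{equation}\label{small}
\|\Phi_{s,t}-\Id\|_3\le\eta,\qquad\|\Psi_{s,t}-\Id\|_3\le\eta,\qquad\|\Phi_{s,t}-\Psi_{s,t}\|_2\le\eta\Delta .
\end{equation}
Let $E_1$ be a superflow for $(F,\Phi)$ and $E_2$ a superflow for $(\check F,\check\Psi)$. If $\dist(E_1(s),E_2(s))\ge2\Delta$, then $\dist(E_1(t),E_2(t))\ge\Delta$ for all $t\in[s,s']$.
\end{proposition}

\begin{proof}
{\it Step 1.} (The moving distance) Let $0<\beta\le\eta\Delta$. We transport by $\Phi\times\check\Psi$, from time $s$, the function
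\[
w_0(x,y):=-|y-x|-\beta\langle x\rangle .
\]
The last term only serves to localize maxima. We use the coordinates $(x,\zeta)$ defined by $y=x+\Delta\zeta$. Then $D_yw_0=-\hat\zeta$ and $D_xw_0=p_0:=\hat\zeta-\beta D\langle x\rangle$. Write the space components of $\Phi_{s,t}$ and $\Psi_{s,t}$ as $x+f(x,p)$ and $x+g(x,p)$. In our coordinates, the map of Lemma~\ref{transport} is
\[
\Theta_t(x,\zeta)=\Bigl(x+f(x,p_0),\ \zeta+\frac{g(x+\Delta\zeta,\hat\zeta)-f(x,p_0)}\Delta\Bigr).
\]
The quotient equals
\[
\int_0^1D_xg(x+\tau\Delta\zeta,\hat\zeta)\,\zeta\,d\tau+\frac{(g-f)(x,\hat\zeta)}\Delta+\frac\beta\Delta\int_0^1D_pf\bigl(x,\hat\zeta-\tau\beta D\langle x\rangle\bigr)D\langle x\rangle\,d\tau .
\]
By \eqref{small}, each of these three terms has $C^2$ norm at most $C(N)\eta$ on $\R^N\times\{\frac1{16}\le|\zeta|\le16\}$, and so does $f(x,p_0)$. If $\eta$ is small, Remark~\ref{invert} applies to $\Theta_t$. We obtain a transported function $w$, defined for $\Delta/4<|y-x|<4\Delta$ and $t\in[s,s']$, of the form
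\[
w(x,y,t)=-\Delta\,G\Bigl(x,\frac{y-x}\Delta,t\Bigr),\qquad G(x,\zeta,t):=|\zeta^0|+\frac\beta\Delta\langle x^0\rangle,\quad(x^0,\zeta^0):=\Theta_t^{-1}(x,\zeta).
\]
Reducing $\eta$, we have
\begin{equation}\label{G}
\Bigl|G-|\zeta|-\frac\beta\Delta\langle x\rangle\Bigr|\le\frac1{10},\qquad|D_xG|+|D_\zeta G-\hat\zeta|\le\frac12,\qquad\|D^2G\|\le C(N).
\end{equation}

\smallskip\noindent{\it Step 2.} (The curvature terms) At a point $(x,y,t)$ of the domain of $w$, set
\[
p:=D_xw=D_\zeta G-\Delta D_xG,\qquad q:=-D_yw=D_\zeta G .
\]
By \eqref{G}, $|p|$ and $|q|$ belong to $[\frac12,\frac32]$, and $|p-q|\le\Delta$. Moreover, for $\alpha,\alpha'\in\R^N$,
\begin{equation}\label{D2w}
D^2w\,(\alpha,\alpha')\cdot(\alpha,\alpha')\ge-C(N)\Bigl(\Delta|\alpha|^2+\frac{|\alpha'-\alpha|^2}\Delta\Bigr).
\end{equation}
Let $\alpha_l$ and $\alpha_l'$ be the columns of $a(x,p)$ and $a(y,q)$. By H2), they are bounded, and both $|\alpha_l-\alpha_l'|$ and $|b(x,p)-b(y,q)|$ are at most $C\Delta$. If $\diag(M_1,M_2)\ge D^2w-\mu I$, then \eqref{D2w} gives
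\begin{align*}
F(M_1,p,x)+\check F(M_2,-q,y)&=\sum_l\bigl(M_1\alpha_l\cdot\alpha_l+M_2\alpha_l'\cdot\alpha_l'\bigr)+b(x,p)-b(y,q)\\
&\ge-C_1(\Delta+\mu),
\end{align*}
with $C_1=C_1(N,F)\geq1$. We apply Lemma~\ref{sums} and let $\mu\to0$. The conclusion is that
\begin{equation}\label{rate}
\gamma'(t)\le C_1\Delta
\end{equation}
at every local maximum of $w-\gamma$ on $\{x\in E_1(t),\ y\in E_2(t)\}$ with $s<t<s'$.

\smallskip\noindent{\it Step 3.} (Conclusion) Set $h_0:=1/(10C_1)$ and $d(t):=\dist(E_1(t),E_2(t))$. Suppose that $d<\Delta$ somewhere in $[s,s']$. By Lemma~\ref{left}, there is $\tau>0$ such that $d(t')\ge d(t)-\Delta/2$ whenever $0\le t'-t\le\tau$. Divide $[s,s']$ into closed intervals of length at most $\tau$, and take the first one that contains a time $t_1$ with $d(t_1)<\Delta$. Then $t_1>s$ and $d\ge\Delta/2$ on $[s,t_1]$. By Lemma~\ref{left} again, there are $t_2\in(s,t_1)$, $x_2\in E_1(t_2)$ and $y_2\in E_2(t_2)$ with $|x_2-y_2|<\Delta$.

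Let $\gamma(t):=2C_1\Delta(t-s)+\e/(t_1-t)$. We maximize $w-\gamma$ over
\[
\{(x,y,t):\ s\le t<t_1,\ x\in E_1(t),\ y\in E_2(t),\ |x-y|\le3\Delta\},
\]
a set contained in the domain of $w$. By \eqref{G}, the value at $(x_2,y_2,t_2)$ is at least $-\frac32\Delta$ if $\beta$ and $\e$ are small. Also by \eqref{G},
\[
w\le-|x-y|-\beta\langle x\rangle+\frac\Delta{10}.
\]
Hence the maximum is attained, at a point where $|x-y|<2\Delta$. At this point the constraint $|x-y|\le3\Delta$ is inactive, and $t>s$ because $d(s)\ge2\Delta$. Since $\gamma'\ge2C_1\Delta$, we have contradicted \eqref{rate}.
\end{proof}

We now iterate.

\begin{theorem}\label{comp}
Let $\Phi,\Psi$ be drivers, and let $h>0$ satisfy $\min\{\varpi_\Phi(h),\varpi_\Psi(h)\}\le\eta/2$. There is $C=C(N,F,T,h)$ such that the following holds. Let $E_1$ be a superflow for $(F,\Phi)$ and $E_2$ a superflow for $(\check F,\check\Psi)$. If $0<\delta\le1$ and
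\[
C\rho(\Phi,\Psi)\le\delta\le\dist(E_1(0),E_2(0)),
\]
then $\dist(E_1(t),E_2(t))\ge\delta/C$ for all $t\in[0,T]$.
\end{theorem}

\begin{proof}
Divide $[0,T]$ into $n$ intervals of length at most $\min\{h,h_0\}$, and set $C:=2^{n+1}/\eta$. Then $\rho(\Phi,\Psi)\le\eta\,2^{-n-1}\delta$, so \eqref{small} holds on the $j$-th interval with $\Delta=2^{-j}\delta$. It suffices to apply Proposition~\ref{step} on each interval in turn.
\end{proof}

In what follows, moduli of continuity are continuous and nondecreasing.

\begin{corollary}\label{compfun}
In the setting of Theorem~\ref{comp}, let $u$ be a level set supersolution with driver $\Phi$ and $v$ a level set subsolution with driver $\Psi$. Assume that $v(\cdot,0)\le u^0\le u(\cdot,0)$, where $u^0$ is uniformly continuous with modulus $\omega$. Then
\[
v(y,t)\le u(x,t)+\omega\bigl(C\max\{\rho(\Phi,\Psi),|x-y|\}\bigr)
\]
whenever the argument of $\omega$ is less than $1$. In particular, $v\le u$ if $\Phi=\Psi$.
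\end{corollary}

\begin{proof}
Let $C\max\{\rho(\Phi,\Psi),|x-y|\}<\delta\le1$, and set $\lambda:=u(x,t)$ and $\lambda':=v(y,t)$. If $\lambda'>\lambda+\omega(\delta)$, the superflows $\{u\le\lambda\}$ and $\{v\ge\lambda'\}$ start at distance at least $\delta$. Theorem~\ref{comp} then gives $|x-y|\ge\delta/C$, a contradiction. We conclude by letting $\delta$ decrease.
\end{proof}

\section{Existence and uniqueness by approximation}\label{sec:exist}

\subsection{Stability with respect to the driver}

\begin{lemma}\label{stab}
Let $\Phi^n$ and $\Phi$ be drivers with $\rho(\Phi^n,\Phi)\to0$. Let $u^n$ be level set solutions with drivers $\Phi^n$, and assume that $u^n\to u$ uniformly. Then $u$ is a level set solution with driver $\Phi$.
\end{lemma}

\begin{proof}
By symmetry we only consider $E=\{u\le\lambda\}$. Let $\e_n:=\sup|u^n-u|$ and $E^n:=\{u^n\le\lambda+\e_n\}$. Then $E\subset E^n$, and every cluster point of a sequence of points of $E^n$ belongs to $E$.

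Given $r\in(0,1)$, Lemma~\ref{left} holds for $E^n$ with the same $\tau$ for all large $n$, since $\varpi_{\Phi^n}\le\varpi_\Phi+\rho(\Phi^n,\Phi)$. Its conclusion therefore passes to $E$, which proves left continuity.

Let now $\vp,\gamma,x_0,t_0$ be as in Definition~\ref{defflow}(b), and let $\mu>0$. Denote by $\widetilde\vp$ and $\widetilde\vp^n$ the extensions of $\vp(\cdot,t_0)-\mu|\cdot-x_0|^2$ transported by $\Phi$ and by $\Phi^n$. Set $\widetilde\gamma:=\gamma+(t-t_0)^2$. By Lemma~\ref{order}, $\widetilde\vp\le\vp$ near $(x_0,t_0)$. Hence $\widetilde\vp-\widetilde\gamma$ has a strict local maximum on $E$ at this point. By Lemma~\ref{transport}(i), $\widetilde\vp^n-\widetilde\gamma$ has local maxima on $E^n$ that converge to $(x_0,t_0)$. Passing to the limit in \eqref{ineq}, we find
\[
\gamma'(t_0)+F\bigl(D^2\vp(x_0,t_0)-2\mu I,D\vp(x_0,t_0),x_0\bigr)\le0,
\]
and we let $\mu\to0$.
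\end{proof}

\subsection{Existence and uniqueness of the level set flow}

\begin{theorem}\label{main}
Let $\Phi$ be an admissible driver, and let $u^0$ be bounded and uniformly continuous, with modulus $\omega$. Then there is a unique level set solution $u$ with driver $\Phi$ and $u(\cdot,0)=u^0$. If $\Phi$ is regular, $u$ is the viscosity solution of \eqref{pde}. Moreover, the following properties hold. In them $C$ depends only on $N$, $F$, $T$ and $\varpi_\Phi$, and the arguments of $\omega$ are assumed to be less than $1$.
\begin{itemize}
\item[(i)] {\rm(Comparison)} If $u^0\le v^0$, the corresponding solutions satisfy $u\le v$.
\item[(ii)] {\rm(Stability)} If $v$ is the solution with datum $u^0$ and admissible driver $\Psi$, then
\[
\sup_{\R^N\times[0,T]}|u-v|\le\omega\bigl(C\rho(\Phi,\Psi)\bigr).
\]
\item[(iii)] {\rm(Continuity)} $|u(x,t)-u(y,s)|\le\omega\bigl(C(|x-y|+\varpi_\Phi(|t-s|)+|t-s|^{1/2})\bigr)$.
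\item[(iv)] {\rm(Geometricity)} The set $\{u\le\lambda\}$ is the largest superflow $E$ for $(F,\Phi)$ with $E(0)\subset\{u^0\le\lambda\}$. In particular, it depends on $u^0$ only through $\{u^0\le\lambda\}$. The analogous statement holds for $\{u\ge\lambda\}$.
\end{itemize}
\end{theorem}

\begin{proof}
{\it Step 1.} (Existence) Let $\Phi^n$ be regular drivers converging to $\Phi$, and let $u^n$ be the viscosity solutions with datum $u^0$. They are level set solutions by Lemma~\ref{visc}. Choose $h$ with $\varpi_\Phi(h)\le\eta/4$. Then $\varpi_{\Phi^n}(h)\le\eta/2$ for large $n$, and Corollary~\ref{compfun} gives
\[
\sup|u^n-u^m|\le\omega\bigl(C\rho(\Phi^n,\Phi^m)\bigr)
\]
for large $n$ and $m$, with a fixed constant $C$. Thus $u^n$ converges uniformly, and the limit is a level set solution by Lemma~\ref{stab}.

\smallskip\noindent{\it Step 2.} (Uniqueness and properties) Uniqueness, (i), (ii) and the case $s=t$ of (iii) follow from Corollary~\ref{compfun}. If $s<t$, Lemma~\ref{left} provides points $x'$ and $x''$, within distance $C_0(\varpi_\Phi(t-s)+\sqrt{t-s})$ of $x$, such that
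\[
u(x',s)\le u(x,t)\le u(x'',s).
\]
This reduces (iii) to the case of equal times.

Finally, let $E$ be as in (iv), and let $\lambda'>\lambda$. By the uniform continuity of $u^0$, the sets $E(0)$ and $\{u^0\ge\lambda'\}$ are at positive distance. Theorem~\ref{comp} yields $E\subset\{u<\lambda'\}$, and we let $\lambda'\searrow\lambda$.
\end{proof}

Every closed set $E^0$ is the zero sublevel set of $\min\{\dist(\cdot,E^0),1\}$. Hence (iv) associates a canonical global evolution with each closed set.

\subsection{Rough and Brownian noise}\label{sec:noise}
Let $H_k\in\cH\setminus\{0\}$ be finitely or countably many Hamiltonians, with
\begin{equation}\label{sum}
c_k:=\|H_k\|_8,\qquad\sum_kc_k<\infty .
\end{equation}
Let $\ell$ be the Banach space of sequences with norm $|\xi|:=\sum_kc_k|\xi^k|$. We equip $\ell\otimes\ell$ with the norm $\sum_{k,l}c_kc_l|\xi^{kl}|$. Fix $\alpha\in(\frac13,\frac12)$. For paths in $C^1([0,T];\ell)$ set $W_{s,t}:=W_t-W_s$, $\mathbb W_{s,t}:=\int_s^tW_{s,r}\otimes dW_r$ and
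\[
\varrho_\alpha(W,W'):=\sup_{s<t}\frac{|W_{s,t}-W'_{s,t}|}{(t-s)^\alpha}+\sup_{s<t}\frac{|\mathbb W_{s,t}-\mathbb W'_{s,t}|}{(t-s)^{2\alpha}} .
\]
The elements of the completion with respect to $\varrho_\alpha$ are the \emph{geometric rough paths}.

We shall use the basic estimates for rough differential equations \cite[Chapter~8]{FH}. Let $f\in C^3_b(\R^n;\mathcal L(\ell,\R^n))$, and let $W$ and $W'$ lie in a ball of radius $\Lambda$ for $\varrho_\alpha$. Then the solutions of $dZ=f(Z)\,dW$ and $dZ'=f(Z')\,dW'$ with the same initial point satisfy
\begin{equation}\label{rde}
|Z_t-Z_s|\le C|t-s|^\alpha,\qquad\sup_t|Z_t-Z_t'|\le C\varrho_\alpha(W,W'),
\end{equation}
where $C$ depends only on $\|f\|_{C^3}$, $\Lambda$, $\alpha$ and $T$.

\begin{lemma}\label{rough}
For $W\in C^1([0,T];\ell)$, let $\Phi^W$ be the regular driver generated by $\sum_k\dot W^k(t)H_k$. On bounded sets for $\varrho_\alpha$ we have
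\[
\varpi_{\Phi^W}(h)\le Ch^\alpha,\qquad\rho(\Phi^W,\Phi^{W'})\le C\varrho_\alpha(W,W').
\]
Consequently, $W\mapsto\Phi^W$ extends to a locally Lipschitz map from geometric rough paths to admissible drivers.
\end{lemma}

\begin{proof}
Fix $s$ and $(x,p)\in\cT_1$. Let $Z_t$ consist of $\Phi^W_{s,t}(x,p)$ and its derivatives in $(x,p)$ up to order three. Differentiating \eqref{char}, we see that $dZ=f(Z)\,dW$, where $f$ involves derivatives of the $H_k$ of order at most four and is polynomial in the derivative variables. Consider a region in which $|P|$, $1/|P|$ and the derivative variables are bounded. By \eqref{sum}, $f$ coincides there with a map of class $C^3_b$, obtained by a cut-off.

The first estimate in \eqref{rde} shows that $Z$ stays in such a region for $|t-s|\le h_1$, with $h_1$ independent of $s$ and $(x,p)$. It also gives the bound on $\varpi_{\Phi^W}(h)$ for $h\le h_1$. Times $t<s$ are treated by reversing the path. Composing a bounded number of these maps and using homogeneity, we find that $Z$ stays in a fixed larger region for all $t\in[0,T]$. After a new cut-off, \eqref{rde} gives both assertions. These uniform bounds ensure that the properties in Definition~\ref{defdriver} pass to the limit along Cauchy sequences.
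\end{proof}

Thus Theorem~\ref{main} solves \eqref{spde} for every geometric rough path. We now turn to white noise. The law \eqref{law} is the case $H_k=\sigma_k|p|$, $a=I-\hat p\otimes\hat p$, $b=0$ of the next theorem.

\begin{theorem}\label{brownian}
Assume H1), H2) and \eqref{sum}, and let $W^k$ be independent standard Brownian motions. Almost surely, their Stratonovich lift $\mathbf W$ is a geometric rough path, and for every bounded and uniformly continuous $u^0$ there is a unique level set solution $u$ of \eqref{spde}, with driver $\Phi^{\mathbf W}$ and datum $u^0$. It has all the properties listed in Theorem~\ref{main}. Moreover:
\begin{itemize}
\item[(i)] {\rm(Wong--Zakai convergence)} Let $u^n$ be the viscosity solution obtained by replacing each $W^k$ with its piecewise linear interpolation of step $2^{-n}T$. There are $\theta>0$ and a finite random variable $C$ such that, almost surely and for $n$ large,
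\[
\sup_{\R^N\times[0,T]}|u^n-u|\le\omega(C2^{-\theta n}).
\]
\item[(ii)] {\rm(Adaptedness)} $u(\cdot,t)$ is a measurable function of the noise up to time $t$.
\item[(iii)] {\rm(Generic non-fattening)} There is a deterministic countable set of levels outside of which $\{u=\lambda\}$ has almost surely zero Lebesgue measure in $\R^N\times[0,T]$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $W^{(n)}$ be the interpolated path. It takes values in $\ell$ almost surely, by \eqref{sum}. For a Brownian motion in $\R^2$, the expected $\varrho_\alpha$-distance between the interpolation and the Stratonovich lift is at most $C2^{-2\theta n}$, for some $\theta=\theta(\alpha)>0$; see \cite[Section~13.3]{FV}. We apply this to each pair of components and sum with the weights $c_k$ and $c_kc_l$. This gives
\[
\mathbb E\,\varrho_\alpha(W^{(n)},\mathbf W)\le C2^{-2\theta n}.
\]
By the Borel--Cantelli lemma, almost surely $\varrho_\alpha(W^{(n)},\mathbf W)\le2^{-\theta n}$ for large $n$. Piecewise linear paths are $\varrho_\alpha$-limits of $C^1$ paths, so $\mathbf W$ is geometric. Lemma~\ref{rough} and Theorem~\ref{main} now give existence and uniqueness.

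The driver of $W^{(n)}$ is regular on each interval of the partition. By uniqueness on each such interval, the associated level set solution is $u^n$. Hence (i) follows from Lemma~\ref{rough} and Theorem~\ref{main}(ii). The same two results, applied on $[0,t]$, show that $u(\cdot,t)$ is a continuous function of the restriction of $\mathbf W$ to $[0,t]$, which proves (ii). Finally, the formula
\[
A\mapsto\mathbb E\int_0^T\!\!\int_{\R^N}e^{-|x|}\chi_A(u(x,t))\,dx\,dt
\]
defines a finite measure on $\R$. It has at most countably many atoms, whence (iii).
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

\begin{remark}[The role of the L\'evy area]
For Hamiltonians independent of $x$, the solution is continuous with respect to uniform convergence of the paths \cite{LS2,Sou}. This fails for \eqref{law}. Take two coefficients $\sigma_1,\sigma_2$ and the paths $W^n_t:=n^{-1/2}(\cos nt,\sin nt)$. They tend to zero uniformly, and they converge for $\varrho_\alpha$ to the pure area rough path with $\mathbb W^{12}_{s,t}=-\mathbb W^{21}_{s,t}=(t-s)/2$. The limit driver is the flow of half the Lie bracket of the two Hamiltonian vector fields. A direct computation shows that it is generated by
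\[
H(x,p)=\tfrac12(\sigma_1D\sigma_2-\sigma_2D\sigma_1)\cdot p .
\]
By Theorem~\ref{main}, the solutions converge to the mean curvature flow with the additional drift $\frac12(\sigma_1D\sigma_2-\sigma_2D\sigma_1)$.
\end{remark}

Passing to graphs, we also obtain a short-time result for equations that are not geometric, with no restriction on the growth of the Hamiltonians.

\begin{proposition}\label{graphs}
Let $K_1,\dots,K_m$, $A$ and $B$ be functions of $(x,p)\in\R^d\times\R^d$, with $A$ matrix valued. Assume that, on each set $\R^d\times B_R$, the $K_k$ are bounded in $C^8$, and $A$ and $B$ are bounded and Lipschitz. Let $v^0$ be bounded and $L$-Lipschitz, and let $W^n$ be $C^1$ paths in $\R^m$ converging to a geometric rough path $\mathbf W$. Then there is $T_*>0$ such that, for large $n$, the problem
\[
\partial_tv+\sum_kK_k(x,Dv)\dot W^{n,k}=\tr\bigl((AA^T)(x,Dv)D^2v\bigr)+B(x,Dv),\qquad v(\cdot,0)=v^0,
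\]
has a bounded viscosity solution $v^n$ on $[0,T_*]$ with $|Dv^n|\le R:=2\sqrt{1+L^2}$. The functions $v^n$ converge uniformly. Neither $T_*$ nor the limit depends on the sequence approximating $\mathbf W$.
\end{proposition}

\begin{proof}
Multiply $K_k$, $A$ and $B$ by a smooth compactly supported function of $p$ that equals $1$ on $B_{R+1}$. Let $v^n$ be the bounded viscosity solution of the truncated problem \cite{CIL}. At a point $(x,z)\in\R^{d+1}$ and a covector $(p,-q)$ with $q>0$, set
\[
H_k:=qK_k(x,p/q),\qquad a:=\begin{pmatrix}A(x,p/q)\\(p/q)^TA(x,p/q)\end{pmatrix},\qquad b:=qB(x,p/q),
\]
and extend these functions by zero for $q\le0$. Then $H_k\in\cH$, conditions H1) and H2) hold, and $u^n:=v^n(x,t)-z$ is a viscosity solution of the corresponding equation \eqref{pde}. By Lemma~\ref{visc}, it is a level set solution.

Choose $T_*\le\min\{h_0,T\}$ with $\varpi_{\Phi^{\mathbf W}}(T_*)\le\eta/2$. For $0<\delta\le1$, the sets $\{u^n\le0\}$ and $\{u^n\ge\delta\}$ start at distance at least $2\delta/R$. For large $n$, Proposition~\ref{step} keeps them at distance at least $\delta/R$ until time $T_*$. Thus $v^n(y,t)-v^n(x,t)=\delta$ implies $|x-y|\ge\delta/R$. It follows that $|Dv^n|\le R$, so the truncation plays no role. Corollary~\ref{compfun} shows that $u^n$ is a Cauchy sequence. Interlacing two approximating sequences shows that the limit is the same for both.
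\end{proof}

\begin{remark}[Limits of the method]
The noise has to be smooth in space, although we have not tried to minimize the number of derivatives in \eqref{sum}. Nothing is claimed for space-time white noise. Crystalline anisotropies are not covered either. The moving distance pairs points whose normals differ by an angle of order $\Delta$, and Step 2 of Proposition~\ref{step} absorbs this through the Lipschitz continuity of $a$, which has no crystalline counterpart.
\end{remark}

\end{document}
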